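\documentclass[letterpaper,leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[height=9.6in,width=5.95in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\I}{{\rm i}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\uno}[1]{\mathbf{1}_{#1}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\title{Joint distributions of suprema of the Airy sheet on half lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cS$ be the Airy sheet and $\cH(\alpha,y)=\sup_{x\leq\alpha}\cS(x,y)$. Quastel and Remenik found the one-point distribution of $\cH$, and the KPZ fixed point gives its law when one argument is held fixed. We obtain an explicit formula for the joint distribution of $\cH(\alpha_0,y_0),\dots,\cH(\alpha_r,y_r)$, for any $r$, when both arguments increase. The same formula gives the joint distribution of the Airy sheet itself at any increasing sequence of points. In particular it supplies the missing case of the two-point distribution of the Airy sheet, as a double integral of Fredholm determinants.
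\end{abstract}

\section{Introduction}

The spatial fluctuations of growth models in the one dimensional KPZ class are described by Airy processes, one for each type of initial data. Curved data lead to the Airy$_2$ process $\mathcal A_2$ \cite{PS}, and half flat data to the Airy$_{2\to1}$ process $\mathcal A_{2\to1}$ \cite{BFS}. Quastel and Remenik \cite{QR} linked the two by proving that
\begin{equation}\label{eq:QR}
\pp\Big(\sup_{t\leq\alpha}\{\mathcal A_2(t)-t^2\}\leq m-\min\{0,\alpha\}^2\Big)=\pp\big(\mathcal A_{2\to1}(\alpha)\leq m\big)=G^{2\to1}_\alpha(m),
\end{equation}
where $G^{2\to1}_\alpha$ is an explicit Fredholm determinant. They explained that going beyond one-point marginals requires a two parameter process, which was not available at the time.

That process is the Airy sheet $\cS(x,y)$, constructed by Dauvergne, Ortmann and Vir\'ag \cite{DOV}. As a function of either variable, $\cS(x,y)+(x-y)^2$ is an Airy$_2$ process. So \eqref{eq:QR} computes the one-point marginals of the field
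\[\cH(\alpha,y)=\sup_{x\leq\alpha}\cS(x,y),\]
which couples the evolutions of all half flat initial conditions through a common noise. The strongest extension of \eqref{eq:QR} so far is the KPZ fixed point formula of Matetski, Quastel and Remenik \cite{MQR}. Combined with \cite{NQR}, it expresses
\begin{equation}\label{eq:fp}
\pp\Big(\sup_{x,y}\{f(x)+\cS(x,y)+g(y)\}\leq0\Big)
\end{equation}
as a Fredholm determinant for general $f$ and $g$. This gives the law of $\cH(\cdot,y)$, and identifies $\cH(\alpha,\cdot)$ with the Airy$_{2\to1}$ process up to a reflection and shifts. See \cite{CLW,BZ} for other approaches to \eqref{eq:QR}, and \cite{LL,Rah} for other formulas for \eqref{eq:fp}.

Joint distributions in which both arguments vary are not of the form \eqref{eq:fp}; see \cite[Remark 4.21]{MQR}. For the sheet, shift invariance \cite{BGW,Dau} handles points in crossing position. If the $x_p$ increase and the $y_p$ decrease, then $(\cS(x_p,y_p))_p$ has the law of $(\mathcal A_2(t_p)-t_p^2)_p$ with $t_p=y_p-x_p$. There are also representations of $\cS$ through the Airy line ensemble \cite{DOV,DS}, and characterizations through the fixed point \cite{DZ}. But to our knowledge no formula was known when the $x_p$ and the $y_p$ both increase, even for two points. We find one here, for $\cH$ and for $\cS$, and for any number of points.

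\subsection{Heuristics}

Take $x_0<x_1$ and $y_0<y_1$, and write $Y_{pq}=\cS(x_p,y_q)$. Formula \eqref{eq:fp} gives the probability that $Y_{pq}\leq t_{pq}$ for all $p,q$ only when the thresholds are additive, that is, when $t_{00}+t_{11}=t_{01}+t_{10}$. We want to impose only $Y_{00}\leq m_0$ and $Y_{11}\leq m_1$. The link between the two is the quadrangle inequality \cite[Section 9]{DOV},
\begin{equation}\label{eq:quad}
\cS(x,y)+\cS(x',y')\geq\cS(x,y')+\cS(x',y)\qquad\text{for }x\leq x',\ y\leq y'.
\end{equation}
If our two constraints hold and $Y_{01}=u$, then $Y_{10}\leq m_0+m_1-u$ automatically. Our event is therefore a disjoint union over $u$ of events with additive thresholds, in each of which the supremum in \eqref{eq:fp} is zero and is attained at the pair $(x_0,y_1)$. (Placing an additive function between a supermodular and a submodular one is the idea of Frank's separation theorem \cite{Frank}.)

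What has to be added to \eqref{eq:fp} is thus the position of the maximizer at both ends. For $r+1$ points we will need the starting points of $r$ geodesics jointly. Each is recorded by a second class particle, and each such particle adds one contour integral.

\subsection{Statement of main results}

By a \emph{profile} we mean a function $f:\rr\to[-\infty,\infty)$ of one of two kinds:
\begin{itemize}
\item $f$ is finite exactly on a nonempty finite set; or
\item $f$ takes values $\gamma_0>\dots>\gamma_s$ on intervals $(-\infty,\beta_0],(\beta_0,\beta_1],\dots,(\beta_{s-1},\beta_s]$, and is $-\infty$ elsewhere.
\end{itemize}
These points or intervals are the \emph{pieces} of $f$. Let $\beta$ be the right end of the support of $f$. Run a Brownian motion $B$ with diffusion coefficient $2$ leftwards from $\beta$, let $\tau=\sup\{x\leq\beta:B(x)\leq f(x)\}$, and set
\begin{equation}\label{eq:Kf}
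K_f(\xi,\eta)=\int_{\rr}dv\,e^{\eta v-\beta\eta^2}\,\ee_{B(\beta)=v}\big[e^{\tau\xi^2-\xi B(\tau)};\,\tau>-\infty\big].
\end{equation}
This is the hitting kernel of \cite{MQR} in Laplace variables (compare \cite{LL}). It is a finite combination of Gaussian integrals; see \eqref{eq:Kfin}, \eqref{eq:rec} and \eqref{eq:u0}.

Fix $r\geq0$, $x_0\leq\dots\leq x_r$ and $y_0<\dots<y_r$. Let either $I_p=(-\infty,x_p]$ for all $p$, or $I_p=\{x_p\}$ for all $p$. For $b,e\in\rr^{r+1}$ define the profiles
\[f_b(x)=\max\{b_p:x\in I_p\},\qquad f'_e(x)=\max\{e_q:x=-y_q\},\]
with $\max\emptyset=-\infty$. Put $K=K_{f_b}$, $K'=K_{f'_e}$ and, for $1\leq p,q\leq r$,
\[\p_p=\p_{b_0}+\dots+\p_{b_{p-1}},\qquad\p'_q=\p_{e_q}+\dots+\p_{e_r}.\]
We will see that $K'$ is smooth in $e$, and that $K$ is smooth in $b$ where the $b_p$ are distinct.

Given $\xi_1,\dots,\xi_k,\eta_1,\dots,\eta_k$, consider the product of $k\times k$ determinants
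\[\det[K(\xi_a,\eta_{a'})]\,\det[K'(\xi_a,\eta_{a'})].\]
Let $\p_{p,a}$ denote $\p_p$ acting only on row $a$ of the first one, and $\p'_{q,a}$ denote $\p'_q$ acting only on row $a$ of the second. These operators commute, so we may define
\begin{align}
R_{pq}&=\oint\frac{dc}{2\pi\I}\prod_{a=1}^k\frac{(\xi_a-c+\p_{p,a})(\xi_a-c+\p'_{q,a})}{(\xi_a-c)(\eta_a-c)},\label{eq:R}\\
\cD&=\det\Big[R_{pq}+\uno{p>q}\sum_{a=1}^k(\p'_{q,a}-\p'_{p,a})\Big]_{p,q=1}^r,\label{eq:D}
\end{align}
where the contour goes counterclockwise around all the $\xi_a$ and none of the $\eta_a$. For $r=0$ we set $\cD=1$.

Finally, choose $\delta>\max\{0,x_r-y_0\}$, let $\Gamma=\{-\delta-2+se^{\pm4\pi\I/5}:s\geq0\}$, orient $\Gamma$ and $\delta+\I\rr$ upwards, and define
\begin{multline}\label{eq:Psi}
\Psi(b,e)=\sum_{k\geq0}\frac{(-1)^k}{(k!)^2}\int_{\Gamma^k}\frac{d\xi}{(2\pi\I)^k}\int_{(\delta+\I\rr)^k}\frac{d\eta}{(2\pi\I)^k}\prod_{a=1}^ke^{(\eta_a^3-\xi_a^3)/3}\\
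\times\cD\Big(\det[K(\xi_a,\eta_{a'})]\det[K'(\xi_a,\eta_{a'})]\Big).
\end{multline}
For $b$ with distinct coordinates the series converges absolutely and $\Psi\geq0$. In the next two results $m\in\rr^{r+1}$ is arbitrary and $b_0=0$.

\begin{thm}\label{thm:H}
With $I_p=(-\infty,x_p]$,
\[\pp\big(\cH(x_p,y_p)\leq m_p,\ p=0,\dots,r\big)=\int_{\rr^r}db_1\cdots db_r\,\Psi(b,-m-b).\]
\end{thm}

\begin{thm}\label{thm:S}
With $I_p=\{x_p\}$,
\[\pp\big(\cS(x_p,y_p)\leq m_p,\ p=0,\dots,r\big)=\int_{\rr^r}db_1\cdots db_r\,\Psi(b,-m-b).\]
\end{thm}

The case $r=0$ of Theorem \ref{thm:H} is \eqref{eq:QR}. Indeed, for $x_0=\alpha$ and $y_0=0$ we have
\[K=e^{-\alpha(\eta^2-\xi^2)}\int_0^\infty d\lambda\,\big(e^{-\lambda(\eta-\xi)}+e^{\lambda(\eta+\xi)}\big),\qquad K'=\int_{m_0}^\infty ds\,e^{-s(\eta-\xi)}.\]
Then \eqref{eq:Psi} is the Fredholm determinant on $L^2(m_0,\infty)$ of minus the kernel
\[e^{\alpha(s-s')}\int_0^\infty d\lambda\,\Ai(s+\alpha^2+\lambda)\big[\Ai(s'+\alpha^2+\lambda)+e^{2\alpha\lambda}\Ai(s'+\alpha^2-\lambda)\big],\]
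which is the kernel of \cite{QR} up to transposition, conjugation and the shift in \eqref{eq:QR}. When all the $x_p$ are equal, Theorem \ref{thm:H} gives the finite dimensional distributions of the Airy$_{2\to1}$ process. The new content is the case of different half lines. For instance, the two sides of \eqref{eq:QR} are realized on one probability space by $\cH(\alpha,0)$ and $\cH(0,-\alpha)$, and the theorem gives their joint law for every $\alpha\neq0$.

For two points the series can be summed. Write $J=\p_1K$, $J'=\p_1'K'$, and define kernels on $\delta+\I\rr$, with measure $d\eta/2\pi\I$, by
\begin{align*}
\mathcal K_c(\eta,\eta')&=\frac{e^{\eta^3/3}}{\eta-c}\int_\Gamma\frac{d\xi}{2\pi\I}\,e^{-\xi^3/3}(\xi-c)\Big(K+\frac{J}{\xi-c}\Big)(\xi,\eta)\Big(K'+\frac{J'}{\xi-c}\Big)(\xi,\eta'),\\
\mathcal R_c(\eta,\eta')&=\frac{e^{\eta^3/3}}{\eta-c}\,J(c,\eta)J'(c,\eta').
\end{align*}

\begin{cor}\label{cor}
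For $r=1$, the probabilities in Theorems \ref{thm:H} and \ref{thm:S} equal
\[\int_\rr db_1\int_{\Gamma-1}\frac{dc}{2\pi\I}\,e^{-c^3/3}\big[\det(I-\mathcal K_c+\mathcal R_c)-\det(I-\mathcal K_c)\big],\]
where $b=(0,b_1)$, $e=-m-b$, and the determinants are given by their Fredholm series.
\end{cor}

For the sheet these kernels are elementary. Let $\Delta=x_1-x_0>0$ and let $\Phi$ be the standard normal distribution function. A Gaussian integration in \eqref{eq:Kf} gives $K=(J+\bar J)/(\eta-\xi)$, where
\[J=e^{b_0(\eta-\xi)-x_0(\eta^2-\xi^2)}\Phi\Big(\tfrac{b_0-b_1+2\Delta\eta}{\sqrt{2\Delta}}\Big),\qquad
\bar J=e^{b_1(\eta-\xi)-x_1(\eta^2-\xi^2)}\Phi\Big(\tfrac{b_1-b_0-2\Delta\xi}{\sqrt{2\Delta}}\Big).\]
Replacing $(x_0,x_1,b_0,b_1)$ by $(-y_1,-y_0,e_1,e_0)$ gives $K'$ and $J'$. Together with shift invariance, Corollary \ref{cor} gives the two-point distribution of the Airy sheet for every pair of points.

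\begin{rem}
We do not obtain all finite dimensional distributions. The argument of Section \ref{sec:deriv} needs the $x_p$ and the $y_p$ to be ordered in the same way. The joint law of the four values $\cS(x_p,y_q)$, $p,q\in\{0,1\}$, is not covered, and neither is that of $\cH(x_0,y_1)$ and $\cH(x_1,y_0)$.
\end{rem}

\subsection{Connection with last passage percolation}

Let $B_i$, $i\in\mathbb Z$, be independent standard Brownian motions. For $i\leq j$ put
\[M_{ij}(t)=\max_{0=s_{i-1}\leq s_i\leq\dots\leq s_j=t}\ \sum_{l=i}^j\big(B_l(s_l)-B_l(s_{l-1})\big).\]
With $\ell(x)=\lfloor2xn^{2/3}\rfloor$, we have
\begin{equation}\label{eq:conv}
n^{-1/3}\big(M_{\ell(x),\,n-\ell(-y)}(n)-2n+\ell(x)+\ell(-y)\big)\xrightarrow[n\to\infty]{}\cS(x,y)
\end{equation}
in finite dimensional distributions. This is \cite[Theorem 1.5]{DOV}, after Brownian scaling and the symmetry $(x,y)\mapsto(-x,-y)$ of the limit \cite{DV}.

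Apart from \eqref{eq:quad} and \eqref{eq:conv}, we use only standard facts about $x\mapsto\cS(x,y)$. It tends to $-\infty$ at infinity, its increments on compact intervals are absolutely continuous with respect to Brownian motion \cite{CH}, and its supremum against a profile has no atoms \cite{MQR}.

Our formula comes from an exact one for the $M_{ij}$, which draws on several earlier ideas. We start from Warren's determinants for reflected and for coalescing Brownian motions, and follow his way of verifying them \cite{War}. The variables $c$ are the auxiliary roots of the nested Bethe ansatz, used for TASEP with second class particles in \cite{CS,dGMW}. The passage to a Fredholm series uses biorthogonalization, in the spirit of \cite{MQR,JR}. Exact formulas for the position of a single geodesic appear in \cite{MFQR,Liu}.

\section{Derivation of the formula}\label{sec:deriv}

We first state the main ingredient, which is a formula for the joint law of the KPZ fixed point and the starting points of its geodesics. The results above are deduced from it in this section, and its proof is postponed to Sections \ref{sec:marks} and \ref{sec:limit}.

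For a profile $f$ let $h(y)=\sup_x\{f(x)+\cS(x,y)\}$. By local absolute continuity, for fixed $y$ the supremum is almost surely attained in exactly one piece of $f$. Let $X(y)$ be a maximizer. An \emph{initial segment} is a union, possibly empty, of the first few pieces of $f$ counted from the left.

\begin{prop}\label{prop:main}
Let $f$ be a profile and let $O_1\subseteq\dots\subseteq O_r$ be initial segments. Define $\Psi(e)$ by \eqref{eq:Psi} with $K=K_f$ and $\delta>\max\{0,\beta-y_0\}$, where now $\p_p$ is the derivative with respect to a constant added to $f$ on $O_p$. Then the series converges absolutely, $\Psi$ is continuous, and for Borel $A\subseteq\rr^r$,
\begin{equation}\label{eq:main}
\pp\Big(h(y_0)\leq-e_0,\ (-h(y_q))_{q=1}^r\in A,\ X(y_q)\in O_q\text{ for }q=1,\dots,r\Big)=\int_Ade_1\cdots de_r\,\Psi(e).
\end{equation}
If every $O_q$ is the whole support of $f$, then $\Psi$ is bounded uniformly for $e$, $\beta$ and $\max f$ in compact sets.
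\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:H} and \ref{thm:S}]
Let $Y_{pq}=\sup_{x\in I_p}\cS(x,y_q)$. Then
\begin{equation}\label{eq:monge}
Y_{pq}+Y_{p'q'}\geq Y_{pq'}+Y_{p'q}\qquad\text{for }p\leq p',\ q\leq q'.
\end{equation}
To see this, let $x$ and $x'$ attain $Y_{pq'}$ and $Y_{p'q}$. If $x\leq x'$, use \eqref{eq:quad}. Otherwise $x'\in I_p$ and $x\in I_{p'}$, and the inequality is immediate.

Suppose that $b$ has distinct coordinates, and take $f=f_b$. Let $O_q$ be the set where the maximum defining $f_b$ is attained by an index $p<q$. These are increasing initial segments, and the two definitions of $\p_q$ agree. Almost surely, $X(y_q)\in O_q$ if and only if
\begin{equation}\label{eq:outer}
\max_{p<q}(b_p+Y_{pq})>\max_{p\geq q}(b_p+Y_{pq}).
\end{equation}
Set $u_0=0$ and
\[u_q(b)=\max_{p<q}(b_p+Y_{pq})-m_q-b_q,\qquad q=1,\dots,r.\]
The map $(b_1,\dots,b_r)\mapsto(u_1,\dots,u_r)$ is triangular. It is a homeomorphism of $\rr^r$ which preserves Lebesgue measure, and we call $b^*$ its unique zero.

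Let $E(b,\varepsilon)$ be the event that $u(b)\in[-\varepsilon,0]^r$, $h(y_0)\leq m_0$, and \eqref{eq:outer} holds for $q=1,\dots,r$. By Proposition \ref{prop:main},
\begin{equation}\label{eq:PE}
\pp(E(b,\varepsilon))=\int_{[-\varepsilon,0]^r}du_1\cdots du_r\,\Psi(b,-m-b-u).
\end{equation}
Dropping the conditions \eqref{eq:outer} and using the last statement of the proposition, we also get $\pp(E(b,\varepsilon))\leq C\varepsilon^r$, locally uniformly in $b$.

Now consider the slacks $\sigma_{pq}=m_q+b_q+u_q-b_p-Y_{pq}$. By construction $\sigma_{pq}\geq0$ for $p<q$, and each column $q\geq1$ has a zero above the diagonal. On $E(b,\varepsilon)$ all the slacks are nonnegative, so $Y_{qq}\leq m_q$ for every $q$.

Conversely, suppose that $Y_{qq}<m_q-\varepsilon$ for every $q$ and that $u(b)\in[-\varepsilon,0]^r$. Then $\sigma_{qq}>0$. We claim that $\sigma_{pq}>0$ for all $p\geq q$. For $p>q$, pick $i\leq q$ with $\sigma_{i,q+1}=0$. Then \eqref{eq:monge} gives
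\[\sigma_{pq}\geq\sigma_{iq}+\sigma_{p,q+1}-\sigma_{i,q+1}\geq\sigma_{p,q+1},\]
and the claim follows by induction on $p-q$. So $E(b,\varepsilon)$ occurs.

Let $\theta$ be continuous with compact support. Since $Y_{qq}$ has no atoms, we have shown that almost surely
\[\varepsilon^{-r}\int_{\rr^r}db\,\theta(b)\uno{E(b,\varepsilon)}\xrightarrow[\varepsilon\to0]{}\theta(b^*)\uno{Y_{qq}\leq m_q\,\forall q},\]
and the left side is bounded by $\|\theta\|_\infty$. Take expectations, using \eqref{eq:PE} and dominated convergence in $b$. This gives
\[\ee\big[\theta(b^*);\,Y_{qq}\leq m_q\ \forall q\big]=\int_{\rr^r}db\,\theta(b)\Psi(b,-m-b).\]
As $\Psi\geq0$, we may let $\theta$ increase to $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $\cD=R_{11}$ is the sum of the residues at $c=\xi_a$. The $a$-th residue replaces row $a$ of the two determinants by $J(c,\cdot)$ and $J'(c,\cdot)$. It replaces the other rows by those of $K+J/(\xi-c)$ and $K'+J'/(\xi-c)$, and brings the factor
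\[-\prod_{a'\neq a}(\xi_{a'}-c)\Big/\prod_{a'}(\eta_{a'}-c).\]
Subtracting multiples of row $a$ shows that the result is regular at $\xi_{a'}=c$. So the $k$ residues contribute equally to \eqref{eq:Psi}, and $c=\xi_a$ may be integrated over $\Gamma-1$. By Andr\'eief's identity in the remaining $\xi$ variables, we obtain the terms of the series for $\det(I-\mathcal K_c+\mathcal R_c)$ that are linear in $\mathcal R_c$. There are no higher order terms, because $\mathcal R_c$ has rank one.
\end{proof}

\section{Reflected Brownian motions with marks}\label{sec:marks}

Fix $N$ and $z\in\mathbb W=\{z_1\leq\dots\leq z_N\}$, and let $Z_j(t)=\max_{1\leq i\leq j}\{z_i+M_{ij}(t)\}$. This is the system of Brownian motions with one-sided reflection: $dZ_j=dB_j+dL_j$, where $L_1=0$ and $L_j$ increases only when $Z_j=Z_{j-1}$. For $t>0$, $Z(t)$ has a density \cite{War}.

For $\kappa\in\{1,\dots,N+1\}$, let $Z^<_j$ and $Z_j^\geq$ be the same maxima restricted to $i<\kappa$ and to $i\geq\kappa$. Both are again reflected systems. By path crossing, $D_j=Z_j^\geq-Z^<_j$ is nondecreasing in $j$ and nonincreasing in $t$. Define the \emph{mark}
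\[\kappa(t)=\min\{j:D_j(t)>0\},\qquad\min\emptyset=N+1.\]
It is nondecreasing in $t$ and in $\kappa$, and right continuous. We have $\kappa(t)>j$ exactly when $Z_j(t)$ is attained by some $i<\kappa$. Two more properties will be needed.

First, if $\kappa(t)=k$ with $2\leq k\leq N$, then $Z_k=Z_k^\geq>Z_k^<\geq Z^<_{k-1}=Z_{k-1}$ at time $t$.

Second, suppose that the mark jumps from $k$ to $k'$ at time $T$, and let $k\leq j<k'$. Then $D_j$ first vanishes at time $T$. It can decrease only while $Z_j^<$ is being pushed, so $Z_j=Z_j^<=Z^<_{j-1}\leq Z_{j-1}$ at time $T$, and hence $Z_{j-1}(T)=Z_j(T)$.

Thus a mark at $k$ moves to $k+1$ as soon as $Z_{k-1}=Z_k$, and does not move otherwise. In particular, marks which meet stay together.

For $\pi\in S_N$ define
\begin{gather*}
G_\pi(c;\kappa,\nu)=\prod_{i=1}^N\Big(1-\frac{w_i}c\Big)^{\uno{i\geq\kappa}-\uno{\pi(i)\geq\nu}},\\
\chi_\pi(\kappa,\nu)=\oint\frac{dc}{2\pi\I c}\,G_\pi(c;\kappa,\nu),\qquad\rho_\pi(\kappa,\nu)=\oint\frac{dc}{2\pi\I}\,G_\pi(c;\kappa,\nu),
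\end{gather*}
where the contour surrounds the $w_i$ but not $0$. Evaluating them by the residues at $0$ and $\infty$ shows that $\chi_\pi$ and $\rho_\pi$ are Laurent polynomials in $w$. Below, the $w_i$ run upwards over $1+\I\rr$ unless stated otherwise.

\begin{lem}\label{lem:trans}
Let $\kappa_1\leq\dots\leq\kappa_r$ and $1\leq\nu_1\leq\dots\leq\nu_r\leq N$. On the event that $\kappa_p(t)>\nu_p$ for all $p$, the density of $Z(t)$ at $z'\in\mathbb W$ is
\begin{equation}\label{eq:trans}
\sum_{\pi\in S_N}\sgn\pi\int\prod_{i=1}^N\frac{dw_i}{2\pi\I}\,w_i^{\pi(i)-i}e^{tw_i^2/2+w_i(z'_{\pi(i)}-z_i)}\,\det\big[\chi_\pi(\kappa_p,\nu_q)-\uno{p>q}\big]_{p,q=1}^r.
\end{equation}
\end{lem}

\begin{proof}
Let $F$ be smooth with compact support in the interior of $\mathbb W$, and let $u(t,z;\kappa)$ be the integral of \eqref{eq:trans} against $F(z')$. The Laplace transform of $F$ decays rapidly on vertical lines. So $u$ is smooth on $[0,\infty)\times\rr^N$, it grows at most exponentially in $z$ along with its derivatives, and $\p_tu=\frac12\Delta u$.

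\smallskip
\emph{Boundary conditions.} Let $z_{k-1}=z_k$, and consider the involution which exchanges $(w_{k-1},\pi(k-1))$ with $(w_k,\pi(k))$. It changes $\sgn\pi$, and it preserves the product in \eqref{eq:trans} multiplied by $w_k$. It also preserves $\chi_\pi(\kappa,\nu)$ for $\kappa\neq k$. Hence $\p_{z_k}u=0$ if no mark is at $k$.

If some marks are at $k$, we claim that moving all of them to $k+1$ does not change $u$. Subtract the first of the corresponding rows of the $r\times r$ determinant from the others. These become constant, and are the same before and after the move. So the two determinants differ in one row only, by
\[\chi_\pi(k,\nu_q)-\chi_\pi(k+1,\nu_q)=-w_k\oint\frac{dc}{2\pi\I c^2}\,G_\pi(c;k+1,\nu_q).\]
This is $w_k$ times an invariant of the involution, which proves the claim.

\smallskip
\emph{Initial condition.} For $\pi=\mathrm{id}$ we have $\chi_\pi(\kappa,\nu)=\uno{\kappa>\nu}$, and
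\[\det\big[\uno{\kappa_p>\nu_q}-\uno{p>q}\big]=\prod_p\uno{\kappa_p>\nu_p}.\]
Indeed, the matrix is unitriangular if the right side is $1$. If instead $\kappa_s\leq\nu_s$, then the block $p\leq s\leq q$ vanishes.

We show that the other permutations contribute nothing at $t=0$ when $z\in\mathbb W$. At $t=0$, a negative power of $w_i$ produces a kernel supported on $z'_{\pi(i)}\geq z_i$, and a nonnegative power produces one supported on $z'_{\pi(i)}=z_i$. Let $j$ be the largest index moved by $\pi$, and let $i=\pi^{-1}(j)$. Then $i<j$ and $\pi(j)<j$.

We claim that $w_i^{j-i}$ times the $r\times r$ determinant has no pole at $w_i=0$. Fix the other variables, distinct and nonzero, and write $\chi_\pi$ as the sum of its residues at $c=w_l$. Those with $l\neq i$ stay bounded as $w_i\to0$. The residue of $\chi_\pi(\kappa_p,\nu_q)$ at $c=w_i$ is
\[\uno{\kappa_p>i}\,\uno{\nu_q\leq j}\prod_{l\neq i}\Big(1-\frac{w_l}{w_i}\Big)^{\uno{l\geq\kappa_p}-\uno{\pi(l)\geq\nu_q}}.\]
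Where it is nonzero, it is of order $w_i^{\kappa_p-\nu_q-1}=O(w_i^{i-j})$. As a matrix in $(p,q)$ it has rank at most one, so the determinant is affine in it. The claim follows.

The term $\pi$ is therefore supported where $z'_j=z_i\leq z_j\leq z'_{\pi(j)}$. This set misses the support of $F$, because $\pi(j)<j$. We conclude that $u(0,z;\kappa)=F(z)\prod_p\uno{\kappa_p>\nu_p}$ on $\mathbb W$.

\smallskip
Finally, apply It\^o's formula to $u(t-s,Z(s);\kappa(s))$. The term involving $dL_k$ vanishes, since $Z_{k-1}=Z_k$ can hold only when no mark is at $k$. The marks jump at most $rN$ times, and by the second boundary condition their jumps do not change $u$. So this process is a martingale, and comparing $s=0$ with $s=t$ finishes the proof.
\end{proof}

Now fix $1\leq j_0<\dots<j_r=N$ and put $j_{-1}=0$. Let $g\in\mathbb W$ be constant on each block $(j_{q-1},j_q]$. Denote by $\mathbf p(g)$ the density of $(Z_{j_1}(t),\dots,Z_{j_r}(t))$ at $(g_{j_1},\dots,g_{j_r})$, on the event that $Z_{j_0}(t)\leq g_{j_0}$ and $\kappa_q(t)>j_q$ for $q=1,\dots,r$. Write $w_{(j)}=w_{\pi^{-1}(j)}$ and $T_q=\sum_{j>j_{q-1}}w_{(j)}$.

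\begin{lem}\label{lem:tie}
We have
\begin{multline*}
\mathbf p(g)=\sum_\pi\sgn\pi\int\prod_{i=1}^N\frac{dw_i}{2\pi\I}\,w_i^{\pi(i)-i-1}e^{tw_i^2/2+w_i(g_{\pi(i)}-z_i)}\\
\times\det\big[\rho_\pi(\kappa_p,j_{q-1}+1)-\uno{p>q}(T_q-T_p)\big]_{p,q=1}^r.
\end{multline*}
\end{lem}

\begin{proof}
Take $\nu_q=j_q$ in \eqref{eq:trans}, and set $z'_{j_q}=g_{j_q}$ for $q\geq1$. Integrate the other $z'_j$ from $z'_{j-1}$ to $g_j$, in decreasing order of $j$, with $z'_0=-\infty$. Each lower limit contributes zero, by antisymmetry in the labels $j-1$ and $j$; this uses that $j$ is not one of the $\nu_q$. We obtain the stated formula with the determinant replaced by
\[\det\big[w_{(j_q)}\big(\chi_\pi(\kappa_p,j_q)-\uno{p>q}\big)\big].\]

Let $j_{q-1}<j<j_q$. If we put $j$ in place of $j_q$ in column $q$, the result is zero, by antisymmetry in the labels $j$ and $j+1$, because $g_j=g_{j+1}$. So we may replace column $q$ by its sum over the block $(j_{q-1},j_q]$. This can be done for each column in turn, since the other columns are symmetric within that block both before and after their own replacement. Since
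\[w_{(j)}\chi_\pi(\kappa,j)=\rho_\pi(\kappa,j)-\rho_\pi(\kappa,j+1),\]
the entries become
\[\rho_\pi(\kappa_p,j_{q-1}+1)-\rho_\pi(\kappa_p,j_q+1)-\uno{p>q}(T_q-T_{q+1}).\]
Now add to each column all the columns to its right, and note that $\rho_\pi(\kappa,N+1)=0$.
\end{proof}

Next we turn this into a series of the form \eqref{eq:Psi}. Set
\[\phi_i(w)=w^{-i}e^{-wz_i},\qquad\psi_j(w)=w^{j-1-N}e^{wg_j},\qquad W(w)=w^Ne^{tw^2/2}.\]
For a function $F$ with a pole of order at most $N$ at $0$, let $\Pi F$ be the unique linear combination of the $\phi_i$ with the same principal part. Define $\Pi'$ in the same way using the $\psi_j$.

Let $C$ be a counterclockwise circle centered at $0$, and let $\Lambda$ be an upward vertical line to its left. We write $\Pi(\xi,\eta)$ for any kernel which is holomorphic in $\eta$ on and inside $C$ and satisfies
\[\Pi F(\xi)=\oint_C\frac{d\eta}{2\pi\I}\,\Pi(\xi,\eta)F(\eta).\]
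It is unique up to $O(\eta^N)$. In the next lemma, $\p_p$ is the derivative with respect to raising all $z_i$ with $i<\kappa_p$, and $\p'_q$ is the derivative with respect to lowering all $g_j$ with $j>j_{q-1}$.

\begin{lem}\label{lem:series}
With $\cD$ given by \eqref{eq:R} and \eqref{eq:D},
\[\mathbf p(g)=\sum_{k=0}^N\frac1{(k!)^2}\int_{\Lambda^k}\frac{d\xi}{(2\pi\I)^k}\oint_{C^k}\frac{d\eta}{(2\pi\I)^k}\prod_{a=1}^k\frac{W(\xi_a)}{W(\eta_a)}\,\cD\Big(\det[\Pi(\xi_a,\eta_{a'})]\det[\Pi'(\xi_a,\eta_{a'})]\Big).\]
\end{lem}

\begin{proof}
Symmetrizing in $w$, Lemma \ref{lem:tie} becomes
\[\mathbf p(g)=\frac1{N!}\sum_{\pi,\pi'}\sgn\pi\sgn\pi'\int\prod_{a=1}^N\frac{dw_a}{2\pi\I}\,\phi_{\pi(a)}(w_a)\psi_{\pi'(a)}(w_a)W(w_a)\det\big[\rho_{pq}-\uno{p>q}(T_q-T_p)\big].\]
Here, with $o_p(a)=\uno{\pi(a)<\kappa_p}$ and $o'_q(a)=\uno{\pi'(a)>j_{q-1}}$, we have $T_q=\sum_ao'_q(a)w_a$, and $\rho_{pq}$ is the sum of the residues at $c=w_1,\dots,w_N$ of
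\[\prod_a(1-w_a/c)^{1-o_p(a)-o'_q(a)}.\]
Multiplication by $T_q$ acts on the integral as $-\p'_q$. By Laplace expansion it is therefore enough to prove, for all $g$, that inserting a minor of $(\rho_{pq})$ in this integral corresponds to applying the same minor of $(R_{pq})$ in the series. Since $\rho_{pq}$ is a Laurent polynomial, we may deform each $w_a$ contour to $\Lambda\cup C$.

\smallskip
\emph{Step 1: residues at variables on $C$ can be discarded.} The residue at $c=w_a$ equals $\mu_aU_{pa}U'_{qa}$, where
\[\mu_a=\frac1{w_a}\prod_{a'\neq a}\Big(1-\frac{w_{a'}}{w_a}\Big),\qquad U_{pa}=o_p(a)\,w_a\prod_{a'\neq a}\Big(\frac{w_a}{w_a-w_{a'}}\Big)^{o_p(a')},\]
and $U'$ is defined likewise from $o'$. Consider the minor with rows $P$ and columns $Q$. By the Cauchy--Binet formula, the integrand is a sum over sets $A$ of size $|P|$ of
\[X_AX'_A\prod_{a\in A}\mu_a\prod_{a=1}^NW(w_a),\qquad X_A=\sum_\pi\sgn\pi\prod_a\phi_{\pi(a)}(w_a)\det[U_{pa}]_{p\in P,\,a\in A},\]
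with $X'_A$ defined likewise from $\psi$, $U'$ and $Q$.

The function $X_A$ has no pole at $w_a=w_{a'}$. If $a\in A$ and $a'\notin A$, the pole of each term is simple, and the residues cancel under the exchange of $\pi(a)$ and $\pi(a')$. If $a,a'\in A$, the two singular columns have opposite residues, so the pole is at most simple. It is then absent, because $X_A$ is symmetric in $w_a$ and $w_{a'}$.

Moreover, $X_A$ is regular at $w_a=0$ for $a\in A$. Indeed, $U_{pa}$ is either zero or vanishes there to order $\kappa_p-1\geq\pi(a)$. The same statements hold for $X'_A$, and $\mu_aW(w_a)$ is also regular at $w_a=0$. So the term $A$ integrates to zero if some $w_a$ with $a\in A$ runs over $C$.

Call $\xi_1,\dots,\xi_k$ the variables on $\Lambda$. We have shown that $\rho_{pq}$ may be replaced by an integral in $c$ around the $\xi_a$ only, on a contour to the left of $C$.

\smallskip
\emph{Step 2: integrating out the variables on $C$.} Consider a product $\prod_u\rho_{p_uq_u}$, and fix the corresponding integration variables $c_u$. The sum over $\pi,\pi'$ gives $\det[\wt\phi_i(w_a)]\det[\wt\psi_j(w_a)]\prod_a\wt W(w_a)$, where
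\[\wt\phi_i=\phi_i\prod_{u:\,i<\kappa_{p_u}}\frac{c_u}{c_u-w},\qquad\wt\psi_j=\psi_j\prod_{u:\,j>j_{q_u-1}}\frac{c_u}{c_u-w},\qquad\wt W=W\prod_u\frac{c_u-w}{c_u}.\]
The matrix $\mathsf A_{ij}=\oint_C\frac{dw}{2\pi\I}\wt\phi_i\wt\psi_j\wt W$ is unitriangular. By Andr\'eief's identity, the integral over the $N-k$ variables on $C$, divided by $(N-k)!$, is $\prod_a\wt W(\xi_a)$ times the coefficient of $\lambda_1\cdots\lambda_k$ in
\[\det\Big(\mathsf A+\sum_a\lambda_a\wt\phi(\xi_a)\wt\psi(\xi_a)^{\sf T}\Big).\]
This coefficient is $\det[\wt\psi(\xi_a)^{\sf T}\mathsf A^{-1}\wt\phi(\xi_{a'})]$.

Let $\phi_i^*$ and $\psi_j^*$ be the polynomials of degree less than $N$ which are dual to the $\wt\phi_i$ and the $\wt\psi_j$ under the residue pairing at $0$. Then $\sum_j\mathsf A_{ij}\psi_j^*=\wt\phi_i\wt W+O(w^N)$, and so $(\mathsf A^{-1})_{ji}=\oint_C\frac{d\eta}{2\pi\I}\,\psi_j^*\phi_i^*/\wt W$. Let $\wt\Pi$ and $\wt\Pi'$ be the analogues of $\Pi$ and $\Pi'$ for the $\wt\phi_i$ and the $\wt\psi_j$. One more application of Andr\'eief's identity shows that the coefficient equals
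\[\frac1{k!}\oint_{C^k}\frac{d\eta}{(2\pi\I)^k}\,\frac{\det[\wt\Pi(\xi_a,\eta_{a'})]\det[\wt\Pi'(\xi_a,\eta_{a'})]}{\prod_a\wt W(\eta_a)}.\]
The other factor $1/k!$ comes from $\binom Nk(N-k)!/N!$. Comparing with \eqref{eq:R}, it remains to show that
\begin{equation}\label{eq:miwa}
\wt\Pi=\prod_u\Big(1+\frac{\p_{p_u}}{\xi-c_u}\Big)\Pi.
\end{equation}
The corresponding identity for $\wt\Pi'$ is the same statement after reversing the order of the $\psi_j$.

\smallskip
\emph{Step 3: proof of \eqref{eq:miwa}.} Differentiate the identity $\Pi\phi_i=\phi_i$, for $i<\kappa_p$. We find that $(\p_p\Pi)F=\Pi(\eta F)-\xi\,\Pi F$ for every $F$ with a pole of order less than $\kappa_p$. Equivalently,
\[\Big(1+\frac{\p_p}{\xi-c}\Big)\Pi\,F=\frac{\Pi((\eta-c)F)}{\xi-c}.\]
This holds for all $z$, so it can be iterated. Applied to $F=\wt\phi_i$, the factors in \eqref{eq:miwa} with $\kappa_{p_u}>i$ therefore return $\wt\phi_i(\xi)$. This identity persists when the $z_l$ with $l<i$ are varied, and $\wt\phi_i$ does not depend on them. So the remaining factors act trivially. The right side of \eqref{eq:miwa} thus fixes every $\wt\phi_i$ and depends only on principal parts, and these two properties characterize $\wt\Pi$.
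\end{proof}

\section{Passage to the limit}\label{sec:limit}

All the limits below are taken by dominated convergence, using the following estimate. Suppose that the $\xi$ and $\eta$ contours are at distance at least $2$. Suppose also that $K$, $K'$ and their derivatives of order at most $r$ are bounded by $\omega_1(\xi)\omega_2(\eta)$. Then
\begin{equation}\label{eq:had}
\big|\cD(\det K\det K')\big|\leq C^kk^{k+r}\prod_{a=1}^k(1+|\xi_a|)^r(1+|\eta_a|)^r\omega_1(\xi_a)^2\omega_2(\eta_a)^2.
\end{equation}
To see this, take the contour in \eqref{eq:R} to be the boundary of the union of the discs of radius $\frac12$ around the $\xi_a$. It has length at most $\pi k$, and on it $|\xi_a-c|/|\eta_a-c|\leq1+|\xi_a-\eta_a|$. Then apply Hadamard's inequality to both determinants. The factor $C^kk^{k+r}$ is summable against $(k!)^{-2}$.

\begin{proof}[Proof of Proposition \ref{prop:main} for finitely supported $f$]
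Let $f$ be supported on $v_1<\dots<v_s$. Take $t=n$ and
\[i_l=\ell(v_l)-\ell(v_1)+1,\qquad j_q=n-\ell(-y_q)-\ell(v_1)+1,\qquad N=j_r.\]
For $i_l\leq i<i_{l+1}$ (with $i_{s+1}=N+1$), and for $j_{q-1}<j\leq j_q$, set
\[z_i=\zeta_l:=\ell(v_l)+n^{1/3}f(v_l),\qquad g_j=2n-\ell(-y_q)-n^{1/3}e_q.\]
Both vectors lie in $\mathbb W$ for large $n$. Let $\kappa_p=i_l$, where $v_l$ is the first point not in $O_p$, and let $\kappa_p=N+1$ if there is no such point.

Since $M_{ij}$ is nonincreasing in $i$, the maxima defining $Z_{j_q}$, $Z_{j_q}^<$ and $Z_{j_q}^\geq$ can be restricted to the indices $i_l$. By \eqref{eq:conv} and the absence of ties in the limit, the left side of \eqref{eq:main} is, for every bounded box $A$, the limit of $\int_Ade\,n^{r/3}\mathbf p(g)$. So we need to show that $n^{r/3}\mathbf p(g)\to\Psi(e)$ locally uniformly.

\smallskip
\emph{The kernels.} Let $\Pi_lF$ be $e^{-w\zeta_l}$ times the part of the Laurent series of $e^{w\zeta_l}F$ with exponents at most $-i_l$. Removing the poles of $F$ block by block, starting from the highest order, gives
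\[\Pi=I-(I-\Pi_1)\cdots(I-\Pi_s).\]
For $|\eta|<|\xi|$, the kernel of $\Pi_l$ is $E_l(\eta)/[E_l(\xi)(\xi-\eta)]$, where $E_l(w)=w^{i_l-1}e^{w\zeta_l}$. For $l<l'$ the ratio $E_l/E_{l'}$ decays in right half planes. So when we compose these kernels, the nested circles can be opened into vertical lines, and we get
\begin{equation}\label{eq:Pin}
-\Pi(\xi,\eta)=\sum_{d\geq1}(-1)^{d-1}\sum_{l_1<\dots<l_d}\int\frac{d\omega_1\cdots d\omega_{d-1}}{(2\pi\I)^{d-1}}\prod_{u=1}^d\frac{E_{l_u}(\omega_u)}{E_{l_u}(\omega_{u-1})(\omega_u-\omega_{u-1})}.
\end{equation}
Here $\omega_0=\xi$, $\omega_d=\eta$, and $\omega_1,\dots,\omega_{d-1}$ run upwards over vertical lines placed in this order between $\Lambda$ and $C$. The kernel $\Pi'$ has the same form, with the points $-y_q$ and the heights $\ell(-y_q)+n^{1/3}e_q-2n$.

Remove from every $E_l$ the common factor $w^{-\ell(v_1)}$, and from its counterpart for $\Pi'$ the common factor $w^{-\ell(-y_r)}e^{-2nw}$. This conjugates the kernels and replaces $W$ by
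\[V(w)=w^{n+1}e^{nw^2/2+2nw}.\]
Normalize $V$ and the $E_l$ to equal $1$ at $w=-1$. With $w=-1+n^{-1/3}\omega$, we then have
\[V(w)\to e^{-\omega^3/3},\qquad E_l(w)\to e^{-v_l\omega^2+f(v_l)\omega}.\]

\smallskip
\emph{Domination.} Fix a large $\delta$. Parametrize $\Lambda$ by $\xi=-1+n^{-1/3}(-\delta+\I\sigma)$. Parametrize $C$ by $\eta=-\varrho e^{\I\vartheta}$, where $\varrho=1-\delta n^{-1/3}$ and $\vartheta=-\sigma n^{-1/3}\in[-\pi,\pi]$. On $\Lambda$ we use $\log(1+x)\leq x$. On $C$ we use
\[\log|V(\eta)/V(-\varrho)|=n\varrho(1-\cos\vartheta)\big(2-\varrho(1+\cos\vartheta)\big)\geq2n\varrho(1-\varrho)(1-\cos\vartheta).\]
For large $n$ these give
\[|V(\xi)|+|V(\eta)|^{-1}\leq C_\delta e^{-\delta\sigma^2/5},\qquad|E_l(\xi)|^{-1}+|E_l(\eta)|\leq C_\delta e^{C_0\sigma^2},\]
with $C_0$ independent of $\delta$. On the intermediate lines, for $l<l'$,
\[|E_l/E_{l'}|\leq C_\delta\big(1+\tfrac12\sigma^2n^{-2/3}\big)^{-c_0n^{2/3}}\]
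for some $c_0>0$. For each $j$ this is $O((1+\sigma^2)^{-j})$, uniformly in large $n$. Derivatives in the heights only add polynomial factors.

Hence $-n^{-1/3}\Pi$ converges, together with its derivatives in the values of $f$, to
\begin{equation}\label{eq:Kfin}
\sum_{d\geq1}(-1)^{d-1}\sum_{l_1<\dots<l_d}\int\frac{d\omega_1\cdots d\omega_{d-1}}{(2\pi\I)^{d-1}}\prod_{u=1}^d\frac{e^{-v_{l_u}(\omega_u^2-\omega_{u-1}^2)+f(v_{l_u})(\omega_u-\omega_{u-1})}}{\omega_u-\omega_{u-1}},
\end{equation}
and similarly for $\Pi'$. For large $\delta$, \eqref{eq:had} lets us pass to the limit in Lemma \ref{lem:series}. Each entry of $\cD$ scales as $n^{-1/3}$. The circle $C$ passes downwards near $-1$, which produces the sign $(-1)^k$. We obtain \eqref{eq:Psi}, with the kernel \eqref{eq:Kfin} and with $-\delta+\I\rr$ in place of $\Gamma$.

\smallskip
\emph{Identification.} In \eqref{eq:Kfin}, write each $e^{\gamma(\omega'-\omega)}/(\omega'-\omega)$ as $\int_{-\infty}^\gamma dv\,e^{v(\omega'-\omega)}$. The $\omega$ integrals then produce heat kernels. The process $e^{x\xi^2-\xi B(x)}$ is a martingale as $x$ decreases, so the term $l_1<\dots<l_d$ equals
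\[\int_\rr dv\,e^{\eta v-\beta\eta^2}\,\ee_{B(\beta)=v}\big[e^{v_1\xi^2-\xi B(v_1)};\,B(v_{l_u})\leq f(v_{l_u})\text{ for all }u\big].\]
By inclusion--exclusion and optional stopping, \eqref{eq:Kfin} is $K_f$.

The heat kernel form also shows that $K_f$ and its derivatives are bounded by
\begin{equation}\label{eq:bound}
C(1+|\eta|)^Ce^{C_0|\xi|^2+\beta(\operatorname{Im}\eta)^2}
\end{equation}
for $\operatorname{Re}\xi\leq-1$ and $\operatorname{Re}\eta$ in a compact subset of $(0,\infty)$, where $C_0$ depends only on $f$. The same holds for $K'$ with $-y_0$ in place of $\beta$.

Between $-\delta+\I\rr$ and $\Gamma$ we have $|e^{-\xi^3/3}|\leq e^{-c_1\delta|\xi|^2}$ for large $|\xi|$, with an absolute constant $c_1>0$. So for large $\delta$ we can deform the $\xi$ contours to $\Gamma$, where the decay is cubic. Since $|e^{\eta^3/3}|=e^{\delta^3/3-\delta(\operatorname{Im}\eta)^2}$ on $\delta+\I\rr$, we can then move $\delta$ to any value above $\max\{0,\beta-y_0\}$. Absolute convergence and continuity follow from \eqref{eq:had}. The last statement of the proposition is proved below, for all profiles at once.
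\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:main}]
Let $f$ take the values $\gamma_0>\dots>\gamma_s$ on the intervals ending at $\beta_0<\dots<\beta_s$. Let $f_n$ be its restrictions to finite sets which contain the $\beta_l$ and increase to a dense subset of $(-\infty,\beta_s]$. The supremum over each piece converges almost surely, so the left side of \eqref{eq:main} converges when $A$ is a box. By \eqref{eq:had}, it suffices to show that $K_{f_n}$ and its derivatives in $\gamma$ converge to those of $K_f$ on our contours, with a bound of the form \eqref{eq:bound} that is uniform in $n$.

Let $u_l(v)$ be the expectation in \eqref{eq:Kf} for the restriction of $f_n$, or of $f$, to $(-\infty,\beta_l]$. For $v\leq\gamma_l$ it equals $\mathfrak m_l(v):=e^{\beta_l\xi^2-\xi v}$. Let $p_x$ be the heat kernel with variance $2x$. For $l\geq1$ and $v>\gamma_l$, the Markov property and optional stopping give
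\begin{equation}\label{eq:rec}
u_l(v)=\int_\rr dv'\,p_{\beta_l-\beta_{l-1}}(v-v')u_{l-1}(v')+\int_{\gamma_{l-1}}^\infty dv'\,P_l(v,v')(\mathfrak m_{l-1}-u_{l-1})(v'),
\end{equation}
where
\[P_l(v,v')=\ee_{B(\beta_l)=v}\big[p_{\tau-\beta_{l-1}}(v'-B(\tau));\,\tau>\beta_{l-1}\big].\]
For $f$ itself, the reflection principle and the Laplace transform of the hitting time give
\begin{equation}\label{eq:u0}
P_l(v,v')=p_{\beta_l-\beta_{l-1}}(v+v'-2\gamma_l),\qquad u_0(v)=e^{\beta_0\xi^2-\xi\gamma_0+\xi|v-\gamma_0|}.
\end{equation}

We claim that $u_l(\gamma_l+v)$ and its derivatives in $\gamma$ converge as $n\to\infty$, and are bounded by $Ce^{C|\xi|^2-(\delta+2)v_+}$ for $\xi\in\Gamma$. For $v\leq0$ this is clear. For $v>0$, note first that $\tau$ and $B(\tau)$ converge almost surely as the finite sets become dense.

When $l=0$, the function $e^{\xi\gamma_0}u_0(\gamma_0+v)$ does not depend on $\gamma$. We have $B(\tau)\leq\gamma_0$, and $\operatorname{Re}\xi^2\geq(\delta+2)^2$ on $\Gamma$. Also, $\beta_0-\tau$ is at least the time $T_v$ that $B$ needs to descend by $v$. Since $\ee\,e^{-(\delta+2)^2T_v}=e^{-(\delta+2)v}$, the claim follows by dominated convergence.

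When $l\geq1$, substitute $\gamma_l+v$ and $\gamma_{l-1}+v'$ for $v$ and $v'$ in \eqref{eq:rec}. The two kernels then depend on $\gamma$ only through $\gamma_{l-1}-\gamma_l>0$, which appears in the argument of a heat kernel. In $P_l$ that argument is at least $v'+\gamma_{l-1}-\gamma_l$, so it stays away from $0$. The probability that $\tau>\beta_{l-1}$ is at most $Ce^{-cv^2}$. So $P_l$ and its derivatives converge, and are bounded by $Ce^{-c(v^2+v'^2)}$ uniformly in $n$. The claim follows by induction.

Since
\[K_{f_n}=e^{-\beta_s\eta^2+\gamma_s\eta}\int_\rr dv\,e^{\eta v}u_s(\gamma_s+v)\]
and $\operatorname{Re}\eta=\delta$, we get the required convergence and bound. This proves \eqref{eq:main} for $f$.

Finally, the estimate used for $l=0$ applies to any profile, with $\max f$ in place of $\gamma_0$ and $\beta$ in place of $\beta_0$. It bounds $K_f$ as in \eqref{eq:bound}, with constants that depend only on $\beta$ and $\max f$. If every $O_p$ is the whole support, then $\p_p$ acts on $K_f$ as multiplication by $\eta-\xi$. The last statement of the proposition now follows from \eqref{eq:had}.
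\end{proof}

\end{document}
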